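\documentclass{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{remark}{\par\smallskip$\triangleleft$ {\bf Remark:}}{$\triangleright$\par\smallskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Airy Fluctuations and the Pokrovsky--Talapov Law at the Edge of a Crystal Facet at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the solid-on-solid surface over a square of side $2N$ at a fixed low positive temperature, with boundary values that force $\nu N$ steps across the square. Here $\nu>0$ is small but independent of $N$, so the surface has a macroscopic facet bordered by a macroscopic curved region. We prove that the level lines at the edge of the facet converge to the Airy line ensemble. In particular the edge has Tracy--Widom fluctuations of order $N^{1/3}$. We also prove that the surface leaves the facet with the Pokrovsky--Talapov exponent $3/2$ and with the predicted amplitude. Thus the behavior known for the polar zones of random rhombus tilings persists in a model with no known exact solution, whose facets are not frozen and whose level lines have overhangs.

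The proof shows that the level lines satisfy an approximate comparison principle on all scales, and then applies a regularity argument for elliptic equations to the random surface itself.
\end{abstract}

\section{Introduction}

This paper concerns the edge of a facet in the \emph{solid-on-solid} (SOS) model of a crystal surface. Write the sites of $\Z^2$ as $(t,x)$, with $x$ vertical. Given a rectangle, integer boundary values and $\beta>0$, the SOS surface is the random integer-valued function $\phi$ with weight
\[
\exp\Big(-\beta\sum_{p\sim q}|\phi(p)-\phi(q)|\Big).
\]
All boundary values below are \emph{staircases}: they are constant on the top side and on the bottom side, and nondecreasing downward along the vertical sides.

The boundary of $\{\phi\ge i\}$ is a set of dual edges. We split every vertex of degree four along the same diagonal and obtain disjoint simple curves. The closed ones are \emph{loops}, and a site enclosed by a loop lies on an \emph{island}. For each level $i$ at which the boundary values jump there is exactly one open curve, called \emph{line $i$}. It runs from the left side to the right side, weakly above line $i+1$. Put $H:=(\log N)^3$, where $N$ is the large parameter. We write $X_i^+(t)$ and $X_i^-(t)$ for the largest and smallest heights of line $i$ over the columns within distance $H$ of $t$.

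Our main example is the square $[-N,N]^2$ with the boundary values
\begin{equation}\label{eq:cliff}
\phi=0\quad\text{for }x\ge0,\qquad \phi=\lfloor \nu N\rfloor\quad\text{for }x<0 .
\end{equation}
The lines repel each other and fan out between the two points where they are pinned. Above line $1$ lies a facet, on which $\phi=0$ apart from small islands. Our goal is to find the asymptotic behavior of the lines next to this facet as $N\to\infty$, with $\beta$ and $\nu$ fixed.

\subsection{Motivation and earlier work.}

A rhombus tiling of a hexagon is a crystal surface at zero temperature, and its polar zones are facets. Baik, Kriecherbauer, McLaughlin and Miller \cite{BKMM1} described the polar and temperate zones by means of discrete orthogonal polynomials. They left open the boundary between the zones, where Johansson had conjectured the Tracy--Widom law, and they treated it in \cite{BKMM2}. The Airy limit has since been proved for the zero-temperature crystal corner \cite{FS}, for generic polygons \cite{AH1}, at the rough-smooth boundary of the two-periodic Aztec diamond \cite{CDF}, and recently for alternating sign matrices and domain-wall six-vertex models \cite{Liao,SixV}. Each of these results depends on exact formulae for the model in question. The characterization in \cite{AH2} does not, but applying it requires control of the top line on the fluctuation scale.

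The physical reason for interest in these models is the prediction that they describe real facets at positive temperature. According to Gruber and Mullins \cite{GM} and Pokrovsky and Talapov \cite{PT}, the surface should leave a facet like the $3/2$ power of the distance. According to Ferrari, Pr\"ahofer and Spohn \cite{FPS}, the last step should fluctuate like the Airy process. For the Ising and SOS models at positive temperature, earlier rigorous work includes the existence and flatness of facets \cite{MS,BSS}. It also includes cube-root bounds for a surface above a wall \cite{CLMST}, where there are only $O(\log N)$ lines. For ordered random walks, an Airy limit is obtained in \cite{DFW} when the number of walks is a small power of their length. We know of no earlier proof of either prediction for the SOS or Ising model at positive temperature. We prove both for the SOS model.

\subsection{Methodology.}

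Near a facet the lines are far apart and should resemble non-intersecting Brownian motions. A direct approximation works only for a small power of $N$ lines, whereas there are $\nu N$ of them. We overcome the following three issues.
\begin{itemize}
\item[(a)] The lines interact through the islands, and this interaction could bind them together (compare \cite{IST}). We use Sheffield's cluster swapping \cite{Sh} to peel the lines off, one at a time, onto independent flat surfaces.
\item[(b)] At spacing $d$ the Brownian description has a relative error $d^{-\alpha}$, which on macroscopic scales does not tend to zero. We show that it still yields an approximate comparison principle. The spacing grows toward the facet, so the errors are summable over scales. An improvement of flatness in the manner of Savin \cite{Sa}, with compactness obtained by the method of Ishii and Lions \cite{IL}, then reaches the scale $N^{1/3}$.
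\item[(c)] This procedure gives a random centering. We show that it is deterministic, since otherwise the minimum of two samples would have a kink.
\end{itemize}
The final step, a comparison with two ensembles of slightly different curvature, follows Aggarwal and Huang \cite{AH1}.

\subsection{Basic assumptions and conventions.}

We fix $\beta$ larger than an absolute constant $\beta_0$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-A})$ for every $A$. The letter $\zeta$ denotes a small fixed positive number, and $K:=N^\zeta$. A \emph{strip} is a rectangle whose height is a power of $N$ so large that its top and bottom sides contribute only exponentially small errors. Rounding to the lattice costs one label and $O(1)$ lattice units, and we do not display it. We interpolate $X_i^\pm(t)$ in $t$ and $i$, with $X^\pm_i=X^\pm_1$ for $0\le i\le1$.

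Let $Z_0$ be the partition function of a strip of width $T$ with constant boundary values. Let $Z(Y)$ be the one with a single line whose right end is $Y$ units above its left end. In \S\ref{sec:one} we show that
\[
F(\xi):=\lim_{T\to\infty}\frac1T\log\sum_Ye^{\xi Y}\frac{Z(Y)}{Z_0}
\]
is even and analytic near $0$, with $F''>0$. The \emph{diffusivity} of a line of slope $b=F'(\xi)$ is $\sigma(b)^2:=F''(\xi)$. All slopes satisfy $|b|\le b_0$, where $b_0<1/100$ is small and fixed.

\subsection{The continuum problem.}\label{sec:continuum}

A \emph{frame} consists of a number of lines $n$, a spacing $d$, a slope $b$ and a base point. In \emph{microscopic units} we subtract the drift $bt$ and measure time in units of $d^2$ and height in units of $\sigma(b)d$. The \emph{frame units} are $n$ times larger, and in them the lines become
\[
u^\pm(\tau,y):=\frac{X^\pm_{i_0+ny}(t_0+nd^2\tau)-x_0-bnd^2\tau}{\sigma(b)\,nd}\,.
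\]
For Brownian lines the limit shape solves Matytsin's equation \cite{Ma}, which here reads
\begin{equation}\label{eq:pde}
u_{\tau\tau}+\partial_yP=0,\qquad P:=\frac{\pi^2}{3g^3},\qquad g:=-u_y .
\end{equation}
We use three families of solutions. The \emph{edge profiles} are
\[
A+B\tau-\tfrac12\kappa\tau^2-c(\kappa)y^{2/3},\qquad y\ge0,\qquad c(\kappa):=(9\pi^2/8\kappa)^{1/3},
\]
with the value $+\infty$ for $y<0$. The \emph{bulk profiles} are
\[
A+B\tau-\frac{\pi^2\mu\,\tau^2}{2w^3(1+\lambda\tau)}-w(1+\lambda\tau)\frac{(1+3\mu y)^{2/3}-1}{2\mu}\,.
\]
This family is invariant under translations and contains the edge profiles for $y>0$. It is parametrized analytically by the values of $u,u_\tau,u_y,u_{\tau y},u_{yy}$ at any one point. The \emph{watermelons} are
\[
A+B\tau+\sqrt{L_1(\tau)L_2(\tau)}\,S(y),\qquad 0\le y\le1 .
\]
Here $L_1,L_2$ are positive affine functions with $L_1'L_2-L_1L_2'=1$, and $S$ is the decreasing quantile function of the semicircle law on $[-2,2]$. A solution of one of these types is \emph{$M$-bounded} on a rectangle if all parameters and coordinates are at most $M$ in absolute value, while the sides of the rectangle and $\kappa,w,1+\lambda\tau,1+3\mu y,L_1,L_2$ are at least $1/M$.

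Let $W(\tau,y):=\sqrt{(1-\tau^2)/2}\,S(y)$. Since $S(y)=2-(3\pi y/2)^{2/3}+O(y^{4/3})$, the function $R^2[W(\tau/R,y/R^3)-\sqrt2]$ tends to an edge profile at rate $R^{-2}$. Watermelons are preserved by changes of frame, by adding affine functions of $\tau$, by reflection, and by $u\mapsto(1+\lambda\tau)u(\tau/(1+\lambda\tau),y)$. These operations generate all edge profiles and all bulk profiles with $\mu\neq0$. Perturbing $\mu$ if it is very small, we obtain the following fact.
\begin{itemize}
\item[(W)] For $R\ge2$, an $M$-bounded profile is within $1/R$ of a watermelon that is $(MR)^C$-bounded in another frame, whose $n$ and $d$ differ from the given ones by factors at most $(MR)^C$. For an edge profile, $y=0$ is the first label of the watermelon.
\end{itemize}

The results are stated in \S\ref{sec:results}. In \S\ref{sec:steps} the lines are related to independent random walks, and in \S\ref{sec:melon} we derive the comparison principle. The regularity theory is in \S\ref{sec:reg}, and the proofs are completed in \S\ref{sec:proof}.

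\section{Results: Asymptotics at the Edge of the Facet}\label{sec:results}

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble \cite{CH}.

\begin{theorem}[Airy fluctuations of the facet edge]\label{thm:airy}
Let $\beta\ge\beta_0$ and $0<\tau_0<1$. There is $\nu_0>0$ with the following property. Fix $0<\nu<\nu_0$ and $|\tau|\le\tau_0$, put $t_N=\lfloor\tau N\rfloor$, and consider the SOS surface with boundary values \eqref{eq:cliff}. There are deterministic numbers $a_N,b_N,\kappa_N$, with $\kappa_N$ bounded away from $0$ and $\infty$, such that with
\[
A_N:=\Big(\frac{2\sigma(b_N)^2N^2}{\kappa_N^2}\Big)^{1/3},\qquad
B_N:=\Big(\frac{\sigma(b_N)^4N}{2\kappa_N}\Big)^{1/3},
\]
we have, for either sign,
\begin{equation}\label{eq:airy}
\frac{X_i^\pm(t_N+A_Ns)-a_N-b_NA_Ns}{B_N}\ \Longrightarrow\ \mathcal A_i(s)-s^2 .
\end{equation}
The convergence is in law, jointly in $i\ge1$ and locally uniformly in $s$. In particular, $(X_1^\pm(t_N)-a_N)/B_N$ converges to the GUE Tracy--Widom distribution.
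\end{theorem}

\begin{theorem}[The Pokrovsky--Talapov law]\label{thm:pt}
In the same setting, for every $\eta>0$ there is $\delta>0$ such that, with probability tending to one,
\[
\left|\frac{a_N-X_i^\pm(t_N)}{B_N(3\pi i/2)^{2/3}}-1\right|\le\eta
\qquad\text{for all } N^{1/100}\le i\le\delta N .
\]
\end{theorem}

Thus at distance $x$ from the facet the height is approximately $\frac2{3\pi}(x/B_N)^{3/2}$, up to small macroscopic distances. The amplitude depends only on the curvature $\kappa_N/N$ of the edge and on the diffusivity of a single line.

\begin{remark}
The numbers $a_N/N$, $b_N$ and $-\kappa_N$ agree with the value and the first two derivatives of the ellipse $\sigma(0)\sqrt{2\nu(1-\tau^2)}$, up to errors that are $o(\sqrt\nu)$ as $\nu\to0$. We have no formula for them at fixed $\nu$. The particular boundary values and the smallness of $\nu$ serve to start an iteration at one macroscopic scale (\S\ref{sec:start}). We do not treat large $\nu$, temperatures near the roughening transition, or the three-dimensional Ising model.
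\end{remark}

\section{Level Lines and Independent Steps}\label{sec:steps}

The SOS weight is log-supermodular. Hence the surface is stochastically increasing in its boundary values. The four functions theorem \cite{AD} states that if nonnegative functions on a distributive lattice satisfy $f_1(a)f_2(b)\le f_3(a\wedge b)f_4(a\vee b)$, then their sums satisfy the same inequality. Since the weight is invariant under adding constants, this gives, for events $E,E'$ and integers $j\ge0$,
\begin{equation}\label{eq:exchange}
\PP(E)\PP(E')\le\PP\big(\{\phi\wedge(\phi'+j):\phi\in E,\ \phi'\in E'\}\big).
\end{equation}

\subsection{Peierls estimates.}

The gradient of $\phi$ is an integer flow on the dual lattice, with sources and sinks where the boundary values jump. Its $\ell^1$ norm is the energy. For an oriented arc $\gamma$, let $|\gamma|$ be its length and $|\gamma|_0$ the $\ell^1$ distance between its ends. For any finite list of arcs,
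\begin{equation}\label{eq:peierls}
\PP(\text{they are parts of level curves, disjoint within each level})\le\prod_\gamma e^{-\beta(|\gamma|-|\gamma|_0)} .
\end{equation}
Indeed, subtract each arc from the flow and add a fixed shortest path with the same ends. This map is injective and lowers the energy by at least $\sum(|\gamma|-|\gamma|_0)$. Subtracting a loop does not change the open lines, because level curves do not cross. So for outermost loops of a given level, \eqref{eq:peierls} also holds conditionally on the lines.

There are at most $C^L$ connected sets of $L$ edges through a given vertex. Hence w.o.p.:
\begin{itemize}
\item[(P1)] No connected set of $L\ge\log^2N$ dual edges has half of its edges on loops contained in it.
\item[(P2)] Every arc of a line satisfies $|\gamma|\le\frac{11}{10}|\gamma|_0+\log^2N$.
\end{itemize}
For (P1), the probability for a given set is at most $e^{-\beta L/4}\prod(1+e^{-\beta|\gamma|/2})\le e^{-\beta L/4+L}$, the product being over the oriented loops in the set.

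We note three consequences. First, if two surfaces satisfy (P1), the clusters of the union of their islands have diameter $O(\log^2N)$. Second, under \eqref{eq:cliff} all lines stay in $|x|\le N/5$. Third,
\begin{itemize}
\item[(P3)] If a line stays in a band of height $w/10$ over $w\ge H^2$ consecutive columns, then $X^+_i-X_i^-\le CH$ at one of these columns.
\end{itemize}
To prove (P3), apply (P2) to the arc between the first and last visits to these columns. Its length is at most $5w/4$, so at most $w/8$ of the columns are crossed more than once. Among the blocks of $10H$ columns there is therefore one that contains at most $100H$ edges of the line and has a singly crossed column among both its first and its last $3H$ columns. Its middle column has the required property.

\subsection{A coupling.}

Let $\bar\phi$ be the height function obtained from $\phi$ by keeping only the lines. Thus $\phi=\bar\phi$ off the islands.

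\begin{lemma}[Comparison of two surfaces]\label{lem:couple}
Let $\phi$ and $\chi$ be SOS surfaces on rectangles containing a set $\cD$. Let $h$ be a deterministic function, and suppose that w.o.p.\ $\bar\chi\ge h$ within distance $H/2$ of $\partial\cD$. There is a coupling in which the following holds w.o.p. If $\bar\phi\le h$ within distance $H/2$ of $\partial\cD$, then every point of line $i$ of $\phi$ in the rest of $\cD$ is within $O(\log^2N)$ of a site where $\bar\chi\ge i$. No hypothesis is needed on parts of $\partial\cD$ where both surfaces have prescribed values with $\phi\le\chi$. The mirror statement also holds.
\end{lemma}

\begin{proof}
Start with independent surfaces. Reveal them outside $\cD$, on the clusters of $\{\phi>\chi\}$ that meet $\partial\cD$, and on the neighbors of these clusters. The unrevealed set has ordered boundary values, so we may resample $\chi$ there to lie above $\phi$. Near $\partial\cD$ the inequality $\phi>\chi$ holds only on islands, so the revealed clusters have diameter $O(\log^2N)$. Hence $\phi\le\chi$ at distance $H/4$ or more from $\partial\cD$. A point of line $i$ borders a long connected subset of $\{\phi\ge i\}$. By (P1), this subset leaves the islands of $\chi$ within distance $O(\log^2N)$.
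\end{proof}

\subsection{A single step.}\label{sec:one}

We need the Ornstein--Zernike decomposition \cite{CIV,DKS,IST} only near the horizontal direction, where it is short. The connected components of the flow form a hard-core gas. The cluster expansion \cite{KP} writes the logarithm of its partition function in any set as $\sum_{\mathsf C}\Phi(\mathsf C)$. The sum is over connected sets $\mathsf C$ of dual vertices in that set, $\Phi$ is translation invariant, and
\begin{equation}\label{eq:kp}
\sum_{\mathsf C\ni v}|\Phi(\mathsf C)|e^{\beta\#\mathsf C/2}\le1 .
\end{equation}
In a strip with one line, let the \emph{step} $\Gamma$ be the component of the flow that contains the line. Its weight, divided by $Z_0$, is
\[
\exp\Big(-\beta|\Gamma|-\sum_{\mathsf C\subset\text{strip},\ \mathsf C\cap\Gamma\ne\emptyset}\Phi(\mathsf C)\Big)
=e^{-\beta|\Gamma|-c_\beta\#\Gamma}\prod_{\mathsf C}e^{\Phi'(\mathsf C,\Gamma)} .
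\]
Here $\#$ counts vertices, $c_\beta=\sum_{\mathsf C\ni v}|\Phi(\mathsf C)|$, and
\[
\Phi'(\mathsf C,\Gamma)=|\Phi(\mathsf C)|\,\#(\mathsf C\cap\Gamma)-\Phi(\mathsf C)1\{\mathsf C\subset\text{strip},\ \mathsf C\cap\Gamma\neq\emptyset\}\ge0 .
\]
Expanding $e^{\Phi'}=1+(e^{\Phi'}-1)$ gives a positive measure on steps \emph{decorated} by finite families of sets $\mathsf C$.

A \emph{break point} is an edge of $\Gamma$ crossing a column that is crossed by no other edge of $\Gamma$ and by no decoration. The break points cut the decorated step into \emph{pieces}, over which the weight factorizes. A piece has a weight $\mathsf w$, a displacement $(T,Y)$, and a size $s=|\text{flow}|+\sum\#\mathsf C$. Each of its $T-1$ inner columns is crossed by extra flow or by a decoration, so $s-T\ge(s-1)/2$. By \eqref{eq:kp}, the sum of $\mathsf we^{\beta T}$ over pieces of size $s$ is at most $C^se^{-\beta(s-1)/8}$. The first and last pieces have modified weights that obey the same bound.

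The piece of size one has weight $e^{-\beta-c_\beta}$. Therefore the equation $\sum\mathsf w\,e^{\xi Y-F(\xi)T}=1$ defines an analytic function $F$ for $|\xi|\le1$, and a probability law on pieces with exponential tails. By renewal theory this is the function $F$ of the Introduction, and $F''>0$ because there are pieces with $T=1$ and $Y=0,\pm1$.

A \emph{free step} of slope $b=F'(\xi)$ is a concatenation of independent pieces with this law. A \emph{pinned step} is the decorated step with prescribed ends. For either kind, let $x(t)$ be the height, in microscopic units, of the first break point at or after time $t$. Put
\[
D:=d^{1/10},\qquad\delta:=d^{-1/20},
\]
and let $E^\delta$ denote the $\delta$-neighborhood of a set $E$ in the uniform norm.

\begin{lemma}[Gaussian approximation]\label{lem:gauss}
Consider at most $d^{1/50}$ independent steps on an interval of microscopic length between $d^{-1/100}$ and $d^{1/50}$. They are either free and start within $D$ columns of its left end, or pinned with displacement at most $d^{1/100}$. Let $B$ be the corresponding Brownian motions or bridges. As $d\to\infty$, uniformly in Borel sets $E$,
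\[
\PP(x\in E)\le(1+o(1))\PP(B\in E^\delta)+e^{-d^{1/20}},
\]
and the same holds with $x$ and $B$ exchanged. All pieces have size at most $D$ except with probability $e^{-d^{1/20}}$.
\end{lemma}

\begin{proof}
Let $G(T,Y)$ be the probability that a free step has a break point at $(T,Y)$. Its generating function in $Y$ solves a renewal equation with exponential tails, and the pieces with $T=1$ make it aperiodic. Fourier inversion through the saddle point gives
\[
G(T,Y)=\frac{\exp\big(-z^2/2+O((1+|z|^3)T^{-1/2})\big)}{m\sqrt{2\pi\sigma^2T}},\qquad z:=\frac{Y-bT}{\sigma\sqrt T},\quad|z|\le T^{1/6},
\]
where $m$ is the mean length of a piece.

Record the heights at the first break points after times about $d^{9/5}$ columns apart. There are $O(d^{0.24})$ increments in all. Discard the event that a piece exceeds $D$, or that a path moves more than $d^{0.94}$ lattice units from its drift between two such times. This event has probability at most $e^{-cd^{0.08}}$, for steps and for Brownian paths. The bound survives pinning, which divides by a density of at least $e^{-Cd^{0.03}}$.

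On the remaining event, sum $G$ over the piece that straddles the next recording time. This cancels the factor $1/m$, and shows that each increment has its Gaussian probability up to a factor $1+O(d^{-0.7})$. So the joint laws of the recorded heights and of the rounded Brownian heights agree up to a factor $1+o(1)$. Between recording times both paths move by $o(\delta)$.
\end{proof}

\subsection{Peeling off the steps.}

Let $\chi$ be an SOS surface in a strip of width $T$, with $n$ lines having distinct ends and with partition function $Z$. Let $Z^{(i)}$ be the partition function with line $i$ alone. Let $\QQ$ be the product law of the $n$ pinned steps, and set $\cZ:=(Z/Z_0)/\prod_i(Z^{(i)}/Z_0)$.

\begin{lemma}[Lines and independent steps]\label{lem:peel}
Let $d$ be large.
\begin{enumerate}
\item $\cZ\ge\exp(-nTDe^{-D})\,\QQ(\text{all pieces have size}\le D,\ x_i-x_{i+1}\ge\delta\text{ for all }i\text{ and }t)$.
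\item There is a coupling of $\chi$ with $n$ decorated steps whose joint law is at most $\QQ/\cZ$. In it, w.o.p., line $i$ of $\chi$ and the line of step $i$ are at Hausdorff distance $O(\log^2N)$.
\item Suppose that $n\ge K$, and that $T$ and the range of the ends are at most $nd^3$. Divide the strip into windows of $d^2$ columns. W.o.p.\ the lines of $\chi$ are such that the following has conditional probability at least $1/2$: for all but $Cn^2/D$ pairs $(i,\text{window})$, each point of either $i$th line over the window is within $10D$ of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
On the event in part 1 the steps are at mutual distance at least $D$ and have at most $nTD$ vertices in all. Their joint weight differs from the product of their weights only through sets $\mathsf C$ that meet two of them. Now use \eqref{eq:kp}.

\emph{The swap.} For two height functions $f,g$ and an edge $pq$, put
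\[
a=|f(p)-f(q)|+|g(p)-g(q)|,\qquad a'=|f(p)-g(q)|+|g(p)-f(q)| .
\]
Using an independent uniform variable, declare the edge closed with probability $\min(1,e^{-\beta(a'-a)})$, and open otherwise. At the two ends of an open edge, $f-g$ has the same strict sign. A closed edge has total weight $e^{-\beta\max(a,a')}$. Hence exchanging $f$ and $g$ on a union of open clusters preserves the weight.

Let $f_0=\chi$, with boundary values from $0$ to $n$. Let $g_1,\dots,g_n$ be independent SOS surfaces with constant boundary values $1,\dots,n$. At stage $i$, exchange $f_{i-1}$ and $g_i$ on the open clusters of those boundary sites where $f_{i-1}<g_i$. Call the results $f_i$ and $g_i'$. Then $g_i'$ has the boundary values of line $i$ alone, and $f_i$ has those of lines $i+1,\dots,n$. Each stage is injective, since the exchanged set is determined by the open edges. So the law of $(g_1',\dots,g_n')$ is at most $1/\cZ$ times the product law. We take their steps and sample the decorations. Note that $\chi\le f_{i-1}\le\max(\chi,g_1,\dots,g_{i-1})$.

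\emph{Defects.} The defects of level $i$ are the following sets, together with their interiors:
\begin{itemize}
\item the outermost loops of level $i$ of $\chi$;
\item the outermost loops of $g_i$, and those of $g_j$, $j<i$, that enclose a site with $g_j\ge i$;
\item the edges whose uniform variable at stage $i$ is at most $e^{-2\beta}$.
\end{itemize}
Given the lines of $\chi$, distinct defects $\gamma$ are all present with probability at most $\prod e^{-\beta|\gamma|/2}$. This follows from \eqref{eq:peierls}. For the second kind, the site must be surrounded by $i-j-1$ further loops, which gives a factor $C|\gamma|^22^{-(i-j)}$ that is summable in $j$. Hence a cluster of defects of diameter at least $s$ touches a given vertex with probability at most $e^{-s}$.

Consider an edge that touches no defect and is not crossed by line $i$ of $\chi$. If it lies below the line, then $f_{i-1}\ge i$ and $g_i\ge i$ at both ends. If it lies above, then $f_{i-1}<i\le g_i$ at both ends, so $a'-a\ge2$ and the edge is open. In neither case is it crossed by the line of $g_i'$.

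Therefore the line of $g_i'$ follows line $i$ of $\chi$, except for excursions through defect clusters attached to that line. Conversely, a point of line $i$ that is not visited lies on an arc whose ends belong to one such cluster. Part 2 now follows from (P2), since w.o.p.\ all clusters have diameter $O(\log^2N)$.

For part 3, call an arc \emph{wasteful} if $|\gamma|\ge2|\gamma|_0+D$. By (P2) the lines lie in a fixed region of area $Cn^2d^6$. By \eqref{eq:peierls}, the probability that they contain disjoint wasteful arcs of total length at least $n^2$ is at most $\exp(-n^2+Cn^2d^6e^{-D})$. The union of the wasteful arcs of a line is covered by two disjoint families. So w.o.p.\ these arcs meet at most $Cn^2/D$ pairs $(i,\text{window})$.

Also mark the windows within distance $10s$ of an attached cluster of diameter $s\ge D$. The conditional expectation of the number of marked pairs is at most $Cn^2d^3e^{-D/2}$. All remaining pairs have the stated property.
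\end{proof}

\section{Watermelons and the Comparison Principle}\label{sec:melon}

Given a watermelon $\Psi$ in a frame, let $\psi_i(t):=n\Psi(t/n,(i-\frac12)/n)$ be its curves in microscopic units. Let $\lambda_1>\dots>\lambda_n$ be Dyson's non-intersecting Brownian motions started at $0$, and set
\[
\mathsf B_i(t):=nA+Bt+L_2(t/n)\,\lambda_i\big(nL_1(t/n)/L_2(t/n)\big).
\]
Given their endpoints, these curves are non-intersecting Brownian bridges. We use three known facts.
\begin{itemize}
\item Non-intersecting bridges are stochastically increasing in their endpoints \cite{CH}.
\item For $\Psi=W$, the top curves near the middle time converge to $\mathcal A_i(s)-s^2$, in the scaling \eqref{eq:airy} determined by their variance and curvature \cite{CH}.
\item Each eigenvalue of an $n\times n$ GUE matrix is within $n^\xi$ local spacings of its quantile with probability $1-O(n^{-A})$, for all $\xi,A>0$ \cite{EYY}. By the H\"older continuity of Hermitian Brownian motion, this holds for $\mathsf B$ at all times simultaneously. We call this \emph{rigidity}.
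\end{itemize}

\subsection{Few lines.}

\begin{lemma}[Sharp Brownian approximation]\label{lem:few}
There is a constant $C_1$ with the following property. Let $\Psi$ be an $M$-bounded watermelon, with $n\ge K$ and $(Mn)^{C_1}\le d$. Put $\delta'=(Mn)^{-2}$. There is an SOS surface with random boundary values whose lines are w.o.p.\ within $\delta'$ of curves $x_i$ that satisfy, for all Borel sets $E$ and all $A$,
\[
\PP(x\in E)\le(1+o(1))\PP(\mathsf B\in E^{\delta'})+O(N^{-A}).
\]
\end{lemma}

\begin{proof}
Let $s=(Mn)^{-4}$. Take the endpoints of $\mathsf B_i-is$ as the ends of line $i$, and condition on them. W.o.p.\ they are at most $(Mn)^C$ in size. Let $z(a)$ be the probability that independent Brownian bridges with these ends have all gaps at least $a$. Confining them to straight tubes gives $z(s/2)\ge\exp(-(Mn)^C)$. The function $z\le1$ is decreasing, and it is log-concave because marginals of log-concave functions are log-concave \cite{Pr}. Hence
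\[
z(-5\delta)/z(5\delta)\le\exp\big(\delta(Mn)^{C}\big)=1+o(1).
\]
Lemma~\ref{lem:gauss} and part 1 of Lemma~\ref{lem:peel} give $\cZ\ge(1-o(1))z(5\delta)$.

Let $x_i$ be the steps of part 2. W.o.p.\ their pieces have size at most $D$, so they follow the lines to within $o(\delta)$ and have gaps at least $-\delta$. By Lemma~\ref{lem:gauss} their law is bounded, in the stated sense, by that of bridges conditioned to have gaps at least $-5\delta$. Subtracting $5i\delta$ from the $i$th bridge makes them non-intersecting. By monotonicity they can then be coupled to lie within $2ns$ of $\mathsf B$.
\end{proof}

\subsection{Many lines.}

In the next statement $d$ may be a constant while $n$ is of order $N$.

\begin{prop}[Concentration of watermelons]\label{prop:many}
There are $\alpha_1>0$ and $d_0$ with the following property. Let $K\le n\le N^3$, $d_0\le d\le N^3$ and $M\le\min(n,d)^{\alpha_1}$. Let $\Psi$ be an $M$-bounded watermelon, and let $\chi$ be the SOS surface whose lines have the same ends as the curves $\psi_i$. Then w.o.p.\ $|u^\pm-\Psi|\le\min(n,d)^{-\alpha_1}$.
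\end{prop}

\begin{proof}
We use microscopic units. In this proof constants $C$ may depend polynomially on $M$. Put $\ell=\lfloor\min(n,d)^{1/100}\rfloor$ and $\eta=\ell^{-1/8}$. Let $v=\Psi_\tau$, let $g$ and $P$ be as in \eqref{eq:pde}, and set
\[
I:=n^2\iint\Big(\frac{v^2}2+\frac{\pi^2}{6g^2}\Big)d\tau\,dy,\qquad
J(P):=\inf_{g'>0}\Big(Pg'+\frac{\pi^2}{6g'^2}\Big)=Pg+\frac{\pi^2}{6g^2}.
\]
We divide the labels into \emph{bundles} of $\ell$ consecutive ones and time into \emph{slabs}. A bundle and a slab form a \emph{cell}.

Let $p_i$ be the total weight of the $i$th pinned step when its pieces are tilted to slope $b$, and let $\cZ'=\cZ\prod p_i$. Continue each step of Lemma~\ref{lem:peel} freely from its last interior break point. The law of the resulting steps is at most $C^n/\cZ'$ times the law of independent free steps, supplied with first and last pieces that have exponential tails.

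\emph{Step 1: a lower bound.} We show that
\begin{equation}\label{eq:lower}
\cZ'\ge\exp(-I-C\eta n^2).
\end{equation}
Use slabs of length $\ell^2$. Let $10c$ be the smallest gap between the $\psi_i$, so that $c\ge1/C$. Require $|x_i-\psi_i|\le c$ at the ends of the slabs.

At most $Cn\ell^{-1/3}$ labels belong to an incomplete bundle or to one on which $g$ exceeds $\ell^{1/3}$. For these labels, and for all labels in the last slab, require $|x_i-\psi_i|\le c$ at all times. By Lemma~\ref{lem:gauss} this costs a factor $e^{-C}$ per label and unit time, and a power of $d$ per label to hit the endpoint.

In any other cell the $\psi_i$ are within $o(c)$ of parallel lines with slope $v$ and spacing $g$. Require the steps to stay $\delta$-separated in the corridor whose walls lie $4c$ beyond the extreme lines. Its width is $w=\ell g+O(C\ell^{1/3})$, and different corridors are disjoint. For Brownian motions, removing the drift costs $\exp(-\ell^3v^2/2-C\ell)$. The separation is arranged by shifting path $i$ by a multiple of $i\delta$. One unit of time in disjoint tubes produces a density at least $e^{-C\ell}$ on the product $U$ of the intervals of radius $c/2$ about the lines.

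The generator of $\ell$ ordered Brownian motions in an interval of length $w$ has ground state $\varphi_0=(2/w)^{\ell/2}\det[\sin(\pi kx_j/w)]$, with energy
\[
E_0(w)=\frac{\pi^2}{2w^2}\sum_{k\le\ell}k^2 .
\]
The product formula for this determinant gives $\langle1_U,\varphi_0\rangle\ge\ell^{-C\ell^2}$. By the spectral theorem, the mass carried from $U$ to $U$ in time $t$ is at least $\langle1_U,\varphi_0\rangle^2e^{-tE_0}$. So the cell has probability at least
\[
\exp\big(-\ell^3(v^2/2+\pi^2/6g^2)-C\ell^{5/2}\big),
\]
uniformly in the starting points. Since $C\ell^3\ll d^{1/20}$, Lemma~\ref{lem:gauss} transfers this bound to steps with pieces of size at most $D$. Multiplying over the cells and using part 1 of Lemma~\ref{lem:peel} gives \eqref{eq:lower}.

\emph{Step 2: an upper bound for one cell.} Now use slabs of length $q=\ell^{1/4}$. Consider $\ell$ free steps whose first and last members start at distance $w$. Let $O$ be the event that, over the slab, their gaps are at least $-\delta$ and their pieces have size at most $D$. For constants $|v|\le C$ and $0\le P\le C$, we claim that
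\begin{equation}\label{eq:cell}
\EE\Big[1_O\exp\Big(v\sum_i\Delta x_i-qPw\Big)\Big]\le\exp\big(q\ell\,(v^2/2-J(P)+C\eta)\big).
\end{equation}
The factor $e^{v\Delta x_i}$ changes the tilt $\xi$ by $O(C/d)$ and contributes $\exp(qv^2/2+o(1))$. So we may take $v=0$.

By Lemma~\ref{lem:gauss} it suffices to bound the probability that Brownian motions with initial spread at most $w+1$ stay ordered. Let $w'=w+3\ell^{7/8}$. Ordered paths leave an interval of length $w'$ with probability at most $e^{-c\ell^{3/2}}$, which is negligible compared with $e^{-Cq\ell}$. The heat kernel at time $1$ has $L^2$ norm at most $1$. So they stay ordered inside the interval with probability at most $w'^{\ell/2}e^{-(q-1)E_0(w')}$. If $w'\le\ell^2$, then \eqref{eq:cell} follows from $Pw'+E_0(w')\ge\ell J(P)$. If $w'>\ell^2$, then $Pw'\ge\ell J(P)-C/\ell$, and we bound the probability by $1$.

\emph{Step 3: summation.} Fix a time $t_*$. Choose slabs $[t_k,t_{k+1}]$ with $t_*$ as an endpoint, all but boundedly many of length $q$ and the others shorter. Let $y_i(t)$ be the highest crossing of column $t$ by line $i$ of $\chi$. These functions are exactly ordered.

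By \eqref{eq:lower} we may discard any event whose probability for free steps is at most $e^{-C'n^2}$, with $C'$ large. Using exponential moments, we may thus assume that $\sum_i\max_t|x_i-\psi_i|\le Cn^2$, and that the pieces larger than $D$ have total size at most $Cn^2$. Part 2 of Lemma~\ref{lem:peel} then gives
\begin{equation}\label{eq:xy}
\sum_i\max_t|x_i-y_i|\le Cn\log^2N+Cn^2/d\le C\eta n^2 .
\end{equation}
The same bound holds for the lowest crossings. At the cost of a factor $2$ in probability we also assume the conclusion of part 3. Then all but $Cn^2/D$ cells are \emph{good}, meaning that their pieces have size at most $D$ and $|x_i-y_i|\le CD^2/d$ throughout. In a good cell $O$ holds.

Let $\bar v_i(t)$ be the value of $v$ at the first label of the bundle of $i$, and let $P_i(t)=P(t/n,i/n)$. Note that $P_0=P_n=0$. Define
\[
\mathcal L(y):=\sum_{k,i}\Big[\bar v_i(t_k)\big(y_i(t_{k+1})-y_i(t_k)\big)-(t_{k+1}-t_k)P_i(t_k)\big(y_i(t_k)-y_{i+1}(t_k)\big)\Big].
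\]
We have $v_\tau+P_y=0$, and $v_\tau$ is H\"older continuous with exponent $2/3$. So the coefficient of an interior value $y_i(t_k)$ is at most $C(q/n)(\ell/n)^{2/3}$ in absolute value, except at boundedly many $k$, where it is at most $Cq/n$. The ends of $y$ and $\psi$ agree. Therefore
\begin{equation}\label{eq:calib}
\mathcal L(y)\ge\mathcal L(\psi)-C\eta n^2\ge n^2\iint(v^2-Pg)-C\eta n^2 .
\end{equation}

On the other hand, the pressure terms in $\mathcal L(y)$ are nonpositive. Keep only those inside complete good cells, with $P_i$ replaced by its minimum over the bundle, and replace $y$ by $x$ there. In the velocity terms, replace $y$ by $x$ using summation by parts and \eqref{eq:xy}. This bounds $\mathcal L(y)$ above by $C\eta n^2$ plus a sum over cells of exponents of the form appearing in \eqref{eq:cell}.

Let $V$ be an interval of about $\eta^{1/2}n$ labels made of bundles, and let $\vartheta=\pm\eta^{1/4}$. Add $\vartheta$ to the velocity in the cells of $V$ before time $t_*$. Apply \eqref{eq:cell} slab by slab, conditioning on each step up to its first break point in the slab. The other cells contribute at most $e^{Cq\ell}$ each, and the choice of the good cells contributes at most $e^{C\eta n^2}$. Comparing with \eqref{eq:calib} and dividing by \eqref{eq:lower}, the terms of order $n^2$ cancel. Apart from the discarded events we obtain
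\[
\PP\Big(\vartheta\sum_{i\in V}\big(x_i(t_*)-\psi_i(t_*)\big)\ge a\Big)\le\exp\big(-a+C\vartheta^2n\,\#V+C\eta n^2\big).
\]
Take $a=C'\eta n^2$. By \eqref{eq:xy}, w.o.p.\ the averages over $V$ of the highest and of the lowest crossings are within $C\eta^{1/4}n$ of the average of the $\psi_i$. The lines are ordered. So the same bound holds for each line with $3\eta^{1/2}n\le i\le n-3\eta^{1/2}n$, in every column.

\emph{Step 4: the extreme lines.} By ordering and symmetry it remains to bound line $1$ from above. The top curve of $\Psi$ is concave. Let $\Upsilon$ be one of its tangents, raised by $C\eta^{1/4}n$. Then line $2k$ lies below $\Upsilon$ for $k=\lceil2\eta^{1/2}n\rceil$, and so do the ends of all lines.

Suppose that line $2k$ lies below a higher parallel $\Upsilon'$ of $\Upsilon$. Take the frame with $4k$ lines and the slope of $\Upsilon$ in which the strip has unit length. In this frame take a fixed watermelon lying strictly above $\Upsilon'$, and its SOS surface $\chi'$. By Step 3, line $3k$ of $\chi'$ lies above $\Upsilon'$ and its line $k$ lies below $\Upsilon'+C\sqrt{kn}$. By Lemma~\ref{lem:couple}, applied to the region above $\Upsilon'$, line $k$ of $\chi$ also lies below $\Upsilon'+C\sqrt{kn}$.

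Halve $k$ repeatedly until it is a small enough power of $n$ for Lemma~\ref{lem:few} to apply. This is allowed because $\zeta$ is arbitrary. At the last stage Lemma~\ref{lem:few} and rigidity bound line $1$ of $\chi'$, and hence line $1$ of $\chi$. The increments sum to at most $C\eta^{1/4}n$. The proposition follows when $\alpha_1$ is small.
\end{proof}

\subsection{The comparison principle.}

We return to the surface $\phi$ with boundary values \eqref{eq:cliff}.

\begin{prop}[Comparison with profiles]\label{prop:comp}
There are $\alpha\in(0,1/100)$ and $d_0$, independent of $\zeta$, and an event $\cG$ of overwhelming probability on which (P1), (P2) and the following hold. Consider any frame with $n\ge K^2$ and $d\ge d_0$, and put $e=\min(n,d)^{-\alpha}$. Let $\Psi$ be an $e^{-1}$-bounded profile on a rectangle whose image lies in $|t|\le N-2H$, $|x|\le N/2$.
\begin{itemize}
\item[(C1)] If $\Psi$ is a bulk profile and $u^+\le\Psi$ on the boundary of the rectangle, then $u^+\le\Psi+e$ inside. The mirror statement holds for $u^-$.
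\item[(C2)] Let $\Psi$ be an edge profile on $[\tau_1,\tau_2]\times[0,y_1]$, where $y=0$ is any label. If $u^+\le\Psi$ on the three sides other than $y=0$, then $u^+\le\Psi+e$ inside. The mirror statement holds for $u^-$.
\item[(C3)] Let $\Psi$ be an edge profile, let $y=0$ be the label $0$, and let $0\le y_0\le1$. If $u^-\ge\Psi(\tau,y+y_0)$ on the same three sides, then $u^-\ge\Psi(\tau,y+y_0)-e$ inside.
\end{itemize}
If $n\le d^\alpha$, the error $e$ in each conclusion can be replaced by a shift of $K/n$ in the argument $y$ of $\Psi$.
\end{prop}

\begin{proof}
By a union bound over a net of polynomial size, it suffices to treat one frame and one profile with a slightly smaller error. Consider the upper bounds. Apply (W), with $R$ a small power of $\min(n,d)$, and then Proposition~\ref{prop:many}. If $\alpha$ is small, we obtain an SOS surface $\chi$, on a slightly wider strip, whose lines are w.o.p.\ within $e/10$ of $\Psi+e/2$. We shift its heights so that corresponding lines have the same labels.

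Let $h$ be the height function whose lines are the curves of $\Psi+e/4$. For (C1), let $\cD$ be the region between the first and last of these curves. For (C2), extend $\cD$ up to $x=0.9N$, where $\bar\phi=0$. The hypothesis gives $\bar\phi\le h$ near $\partial\cD$. On the vertical sides this uses the $H$ extra columns in the definition of $X^+$. Lemma~\ref{lem:couple} now gives the conclusion.

The lower bounds are symmetric. In (C3) the lines of $\chi$ with nonpositive labels only lower $\bar\chi$ near the top of $\cD$, which is the favorable direction.

If $n\le d^\alpha$, take $R$ to be a large power of $n$, and use Lemma~\ref{lem:few} and rigidity in place of Proposition~\ref{prop:many}. Shift the labels of $\chi$ by $K/2$ instead of raising its lines by $e/2$.
\end{proof}

\section{Regularity at the Edge}\label{sec:reg}

This section is deterministic, and all surfaces belong to $\cG$. We argue along sequences with $N\to\infty$ and suppress the index. The \emph{upper limit} of functions $v$ at a point $z$ is the largest limit of their values at points tending to $z$. The \emph{lower limit} is defined likewise.

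\subsection{Linearization.}

\begin{lemma}[The linearized equation]\label{lem:lin}
Let $n,d\to\infty$, let the bulk profiles $\Phi$ converge to $\Phi_\infty$, and let $\epsilon\to0$. Suppose that the error in (C1) is $o(\epsilon)$. If $(u^+-\Phi)/\epsilon$ is locally bounded above, its upper limit is a viscosity subsolution of
\begin{equation}\label{eq:lin}
v_{\tau\tau}+\pi^2\big((\partial_y\Phi_\infty)^{-4}v_y\big)_y=0 .
\end{equation}
If $(u^--\Phi)/\epsilon$ is locally bounded below, its lower limit is a supersolution.
\end{lemma}

\begin{proof}
Suppose that a smooth function $f$ touches the upper limit $v$ from above at $z_0$ and makes the left side of \eqref{eq:lin} negative there. Add a positive definite quadratic to $f$, so that the equation holds at $z_0$ and $v\le f-c|z-z_0|^2$ nearby. Let $\Psi$ be the bulk profile whose five defining derivatives at $z_0$ are those of $\Phi+\epsilon f$. Then $(\Psi-\Phi)/\epsilon$ converges in $C^3$ to a solution of \eqref{eq:lin} with the same second-order Taylor polynomial as $f$. Hence $u^+\le\Psi-c'\epsilon$ on the boundary of a small square about $z_0$, while $u^+\ge\Psi-o(\epsilon)$ somewhere inside along a subsequence. This contradicts (C1).
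\end{proof}

\subsection{Improvement of flatness.}

Let $N\le\cN\le N^2$, and measure $t$ from $t_N$. For $p=(a,b,\kappa)$ put
\[
\Pi_p(t,i):=a+bt-\frac{\kappa t^2}{2\cN}-\Big(\frac{9\pi^2\sigma(b)^4\cN}{8\kappa}\Big)^{1/3}i^{2/3},
\]
with the value $+\infty$ for $i<0$. \emph{Scale $r$} means the frame with $n=r^3\cN$, $d=1/r$ and slope $b$. In this frame $\Pi_p$ is an edge profile. We keep $\kappa$ in a fixed compact subset of $(0,\infty)$, $|b|\le b_0/2$, and all rectangles in the region of Proposition~\ref{prop:comp}. Set
\[
|p-p'|_r:=\frac{|a-a'|}{r^2\cN}+\frac{|b-b'|}r+|\kappa-\kappa'| .
\]

\begin{definition}[Flatness]
The surface is $(\eps,k)$-flat at scale $r$ with parameter $p$ if, for $|t|\le r\cN$ and $1\le i\le r^3\cN$,
\[
\Pi_p(t,i+k)-\eps r^2\cN\le X_i^-(t)\le X_i^+(t)\le\Pi_p(t,i-k)+\eps r^2\cN .
\]
\end{definition}

\begin{prop}[Improvement of flatness]\label{prop:flat}
There are $\theta\in(0,1)$ and $C_0,\eps_*,r_*>0$ such that the following holds for large $N$. Let a surface in $\cG$ be $(\eps,k)$-flat at scale $r\le r_*$ with parameter $p$, where $\eps\le\eps_*$ and $n\ge K^{20}$. Assume one of the following:
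\begin{itemize}
\item Case I: $k=0$ and $\eps\ge\min(n,d)^{-\alpha/2}$.
\item Case II: $n\le d^\alpha$, $k\le K^2$ and $\eps\ge n^{-4/5}$.
\end{itemize}
Then it is $(\theta^{1/2}\eps,k')$-flat at scale $\theta r$ with a parameter $p'$ such that $|p-p'|_r\le C_0\eps$. Here $k'=0$ in Case I and $k'=k+K$ in Case II.
\end{prop}

\begin{proof}
It suffices to prove the conclusion along a subsequence of any sequence with $\eps,r\to0$ and $N\to\infty$. Let $\Phi$ be the profile $\Pi_p$ in the frame, and put $v^\pm=(u^\pm-\Phi)/\eps$. In both cases $k/n=o(\eps)$, so $|v^\pm|\le C$ eventually on compact subsets of $(-1,1)\times(0,1)$. A square of side $h\ge h_0:=\eps^{21/20}$ corresponds to the frame $(hn,d)$. In the original units, the error in (C1) for that frame is at most $\eps^{11/10}$.

\emph{Step 1: there are no jumps.} Let $z,z'$ lie in a compact subset, with $|z-z'|=o(\eps)$, and let the label of $z$ be at least that of $z'$. We claim that
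\begin{equation}\label{eq:nojump}
v^+(z)\le v^-(z')+o(1).
\end{equation}
Since $u^+$ decreases in $y$, we may assume that the labels agree. Apply (P3) with $w=\eps nd^{3/2}$. It gives a point $z_0$ with this label, at distance $o(\eps)$, where $u^+-u^-=o(\eps)$.

Pass to the frame $(\eps n,d)$ centered at $z_0$. There $u^\pm$ are within $O(1)$ of a linear function that strictly decreases in $y$. Fix $y_1$ so large that $u^+(\tau,y_1)\le u^+(0,0)$ for $|\tau|\le1$. Given $\vartheta>0$, choose $\kappa$ with $c(\kappa)y_1^{2/3}\le\vartheta$, and then choose $B$ large. The edge profile
\[
u^+(0,0)+\vartheta+B\tau-\tfrac12\kappa\tau^2-c(\kappa)y^{2/3}
\]
lies above $u^+$ on the three relevant sides of $[0,1]\times[0,y_1]$. Use (C2), and argue likewise for negative times. This gives $u^+(\tau,0)\le u^+(0,0)+o(1)$ when $\tau=o(1)$. The mirror argument gives $u^-(\tau,0)\ge u^-(0,0)-o(1)$, and \eqref{eq:nojump} follows.

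\emph{Step 2: compactness.} We may assume that the curvature of $\Phi$ converges. With $s$ a suitable constant multiple of $y^{1/3}$, equation \eqref{eq:lin} becomes
\begin{equation}\label{eq:r4}
v_{\tau\tau}+v_{ss}+\frac2sv_s=0 .
\end{equation}
Measure distances in the coordinates $(\tau,s)$. We claim that $v^+(z)\le v^-(z')+o(1)$ whenever $z$ and $z'$ tend to the same interior point $z_*$.

Suppose instead that the difference stays above $\vartheta>0$. Choose $L\to\infty$ so slowly that $L\le\log(1/\eps)$ and $L\max(|z-z'|,h_0)^{1/20}\to0$. For a large fixed $A$, maximize
\[
v^+(z)-v^-(z')-L\max(|z-z'|,h_0)^{1/20}-A|z-z_*|^2
\]
over pairs in a small closed disc about $z_*$. From now on $(z,z')$ denotes the maximizer, and $h=\max(|z-z'|,h_0)$. The maximum is at least $\vartheta-o(1)$. So $h\to0$, the points stay away from the boundary of the disc, and $v^+(z)-v^-(z')\ge\vartheta-o(1)$. Set
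\[
U(\xi)=\frac{v^+(z+h\xi)-v^+(z)}{Lh^{1/20}},\qquad V(\xi)=\frac{v^-(z'+h\xi)-v^-(z')}{Lh^{1/20}},\qquad\omega=\frac{z-z'}h .
\]
Maximality gives, locally uniformly,
\begin{equation}\label{eq:double}
U(\xi)-V(\xi')\le\max(|\omega+\xi-\xi'|,h_0/h)^{1/20}-1+o(1).
\end{equation}
Thus $U$ is locally bounded above and $V$ is locally bounded below.

Pass to a subsequence along which $\omega$, $z$, the hypographs of $U$ and the epigraphs of $V$ converge. Then every value of the upper limit $U_\infty$ and of the lower limit $V_\infty$ is attained along the whole subsequence, so \eqref{eq:double} passes to the limit. Apply Lemma~\ref{lem:lin} in the frame $(hn,d)$, with $\epsilon=\eps Lh^{-19/20}\le L\eps^{1/400}$. The error there is at most $\eps^{11/10}/h=o(\epsilon)$. It follows that $U_\infty$ is subharmonic and $V_\infty$ is superharmonic in the plane. Since $U_\infty(0)\ge0\ge V_\infty(0)$, both are finite almost everywhere.

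Suppose first that $h=o(\eps)$ along a subsequence. Choose points $\xi$ and $\xi'$ of finiteness such that $\omega+\xi-\xi'$ has positive second coordinate. As $Lh^{1/20}\to0$, we obtain two points that contradict \eqref{eq:nojump}.

Otherwise $h\gg h_0$ and $|\omega|=1$. Let $\xi$ run over a small circle about $0$, and put $\xi'=\xi-2(\xi\cdot\omega)\omega$. By the mean value inequalities and \eqref{eq:double}, the average of $(1+2\xi\cdot\omega)^{1/20}-1$ is nonnegative. This contradicts strict concavity, and the claim is proved.

Since $v^-\le v^+$, both functions converge locally uniformly, along a subsequence, to one bounded continuous function $v$. By Lemma~\ref{lem:lin} it solves \eqref{eq:r4}.

\emph{Step 3: the new profile.} The function $sv$ is harmonic and vanishes at $s=0$. By odd reflection,
\[
v=v_0+v_1\tau+v_2(\tau^2-s^2/3)+O(|\tau|^3+s^3),
\]
with bounded coefficients. The three polynomials are multiples of the derivatives of $\Phi$ with respect to its parameters $A$, $B$ and $\kappa$. So there is an edge profile $\Phi'$, with parameters changed by $O(\eps)$, such that eventually
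\[
|u^\pm-\Phi'|\le C\theta^3\eps\qquad\text{for }|\tau|\le2\theta,\quad y_1\le y\le\theta^3,\quad y_1:=\theta^{15/2}.
\]
The constant $C$ does not depend on $\theta$.

It remains to treat $y\le y_1$. For $|\tau_1|\le\theta$ consider the rectangle $[\tau_1-\theta,\tau_1+\theta]\times[0,y_1]$. Changing the curvature of $\Phi'$ by $\mp2C'\eps/\theta^2$ gives edge profiles
\[
\Psi^\pm=\Phi'\pm C'\eps\,\frac{(\tau-\tau_1)^2}{\theta^2}\pm C''\theta^3\eps+O\Big(\frac{C'\eps\,y^{2/3}}{\theta^2}\Big).
\]
The last term is $O(C'\theta^3\eps)$. Choose $C'$ and then $C''$ large. Then $\Psi^-(\tau,y+k/n)\le u^-$ and $u^+\le\Psi^+(\tau,y-k/n)$ on the two vertical sides, by flatness, and on $y=y_1$, by the previous estimate. Apply (C2) to the labels beyond $k$, and apply (C3). At $\tau=\tau_1$ we get an error $C\theta^3\eps$, with the label shift $k'$.

The slope $b$ has changed by $O(\eps r)$, so the change in $\sigma(b)$ is $o(\eps)$. Hence the surface is $(C\theta\eps,k')$-flat at scale $\theta r$. We choose $\theta$ with $C\theta\le\theta^{1/2}$.
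\end{proof}

\section{Proofs of the Theorems}\label{sec:proof}

\subsection{The iteration.}\label{sec:start}

Take the frame with $n=\lfloor\nu N\rfloor$, $nd^2=N$ and $b=0$, and put $\cN=nd^3$. Thus $d\sim\nu^{-1/2}$. Take a watermelon pinched at times slightly outside $[-1,1]$, and shift it up or down just enough that all its ends at $\tau=\pm1$ lie on one side of $0$. Lemma~\ref{lem:couple} and Proposition~\ref{prop:many} show that w.o.p.\ $|u^\pm-W|$ is bounded by a quantity that tends to $0$ with $\nu$.

Now expand $W$ about the point $(\tau,0)$. At scale $r_0=\rho/d$ it differs from an edge profile by $O(\rho)$. Let $\rho\to0$ slowly enough as $\nu\to0$. Then w.o.p.\ the surface is $(\eps_0,0)$-flat at scale $r_0$ with a deterministic parameter $p_0$. Here $\eps_0\ge r_0^{\alpha/2}$ does not depend on $N$ and tends to $0$ with $\nu$.

Among the scales $\theta^jr_0$, let $r_1$ and $r_2$ be those whose numbers of lines satisfy $n_1\asymp\cN^{\alpha/4}$ and $n_2\asymp n_1^{1/10}$. Fix $\zeta$ so small that $K^{100}\le n_2^\alpha$.

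On $\cG$, iterate Case I of Proposition~\ref{prop:flat} from $r_0$ down to $r_2$. At stage $j$ the flatness is the larger of $\theta^{j/2}\eps_0$ and $\min(n,d)^{-\alpha/2}$. These numbers sum to $O(\eps_0)+o(1)$, so the parameters stay close to $p_0$ when $\nu$ is small.

Next restart at $r_1$ and iterate Case II down to $r_2$. The label shift stays below $CK\log N\le K^2$. Since $(r_2/r_1)^{1/2}\asymp n_2^{-3/2}$, the surface is $(\eps_2,K^2)$-flat at scale $r_2$, where $\eps_2:=n_2^{-4/5}$. Call its parameter $p$.

The two iterations approximate the same line, with label $n_2/2$. So their final parameters differ by $O(n_2^{-\alpha/2})$ in the norm $|\cdot|_{r_2}$. Put
\[
\bar\eps(r):=C\big(\eps_0(r/r_0)^{1/2}+r^{\alpha/2}+n_2^{-\alpha/2}\big).
\]
Let $E_p$ be the event that (P1) holds and that, with parameter $p$, the surface is $(\bar\eps(r),0)$-flat at every scale $r\in[r_2,r_0]$ and $(2\eps_2,K^2)$-flat at scale $r_2$. We have shown that w.o.p.\ $E_p$ holds for some $p$ in a fixed net of at most $N^{20}$ points, all satisfying $|p-p_0|_{r_0}\le\eta_0:=\bar\eps(r_0)$.

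\subsection{The centering is deterministic.}

Call a point $p$ of the net \emph{likely} if $\PP(E_p)\ge N^{-21}$. With probability tending to one, $E_p$ holds for some likely $p$.

\begin{lemma}[Likely parameters agree]\label{lem:det}
If $\nu$ is small and $N$ is large, any two likely parameters satisfy $|p-p'|_{r_2}\le\eps_2\log N$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eta_0\to0$ and $N\to\infty$. The function $r\mapsto|p-p'|_r$ is continuous and is at most $2\eta_0$ at $r_0$. If its value at $r_2$ is at most $\sqrt{\eta_0}$, take $r=r_2$. If not, take $r$ where it equals $\sqrt{\eta_0}$. In both cases $\Delta:=|p-p'|_r$ tends to $0$, while the flatness errors and the error in (C1) at scale $r$ are $o(\Delta)$.

Let $\Phi$ and $\Phi'$ be the two profiles in the frame of $p'$. Along a subsequence, $(\Phi-\Phi')/\Delta$ converges to a nonzero polynomial $f=f_0+f_1\tau+f_2(\tau^2-s^2/3)$. Exchanging $p$ and $p'$ if necessary, we may assume that $f$ is positive at some interior point. Choose $c>0$ so small that $f>c/s$ there. Since $|\Phi'_y|$ is proportional to $1/s$, we can choose integers $j\asymp\Delta n$ with
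\[
\big(\Phi'(\tau,y-j/n)-\Phi'(\tau,y)\big)/\Delta\to c/s .
\]
By \eqref{eq:exchange}, the surfaces $\phi\wedge(\phi'+j)$ with $\phi\in E_p$ and $\phi'\in E_{p'}$ have total probability at least $N^{-42}$. So one of them belongs to $\cG$.

Its line $i$ lies below line $i$ of $\phi$ and below line $i-j$ of $\phi'$. By (P1) for $\phi$ and $\phi'$, it cannot go further than $O(\log^2N)$ into the region below both. Hence, for this surface, $(u^\pm-\Phi')/\Delta$ converges locally uniformly to $\min(f,c/s)$. By Lemma~\ref{lem:lin} this function solves \eqref{eq:r4}, so it is analytic. But it equals $f$ near $s=0$ and equals $c/s$ on another open set. This is a contradiction.
\end{proof}

Choose a likely parameter $p_N=(a_N,b_N,\kappa)$ and put $\kappa_N=\kappa N/\cN$. By Lemma~\ref{lem:det}, with probability tending to one and with parameter $p_N$, the surface is $(2\bar\eps(r),0)$-flat at all scales $r\in[r_2,r_0]$ and $(C\eps_2\log N,K^2)$-flat at scale $r_2$. The bound $|p_N-p_0|_{r_0}\le\eta_0$ gives the approximate values stated in the Remark of \S\ref{sec:results}.

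\begin{proof}[Proof of Theorem~\ref{thm:pt}]
For line $i$, use the flatness at the scale $r=(i/\cN)^{1/3}$. This is allowed because $n_2\le N^{1/100}$. The relative error is $O(\bar\eps(r))$, which is small when $i\le\delta N$ and $\delta$ is small. The coefficient of $i^{2/3}$ in $\Pi_{p_N}$ is $-B_N(3\pi/2)^{2/3}$.
\end{proof}

\subsection{The Airy limit.}

\begin{proof}[Proof of Theorem~\ref{thm:airy}]
Let $\mathcal X_i^\pm(s)$ be the left side of \eqref{eq:airy}. Put $T=r_2\cN/A_N\asymp n_2^{1/3}$ and $m=K^9$. With probability tending to one, the two flatness statements at scale $r_2$ give, for $|s|\le T$,
\[
\big|\mathcal X_i^\pm(s)+s^2+(3\pi i/2)^{2/3}\big|\le
\begin{cases}
Cn_2^{2/3-\alpha/2},&1\le i\le m,\\
Cn_2^{-2/15}\log N+CK^2m^{-1/3}\le C/K,&i=m .
\end{cases}
\]
Let $\vartheta=n_2^{-\alpha/4}$. Consider the two edge profiles obtained from $\Pi_{p_N}$ by multiplying the curvature by $1\mp\vartheta$ and adding $\pm K^{-1/2}B_N$. By (W) and Lemma~\ref{lem:few}, there are SOS surfaces $\chi^\pm$ that follow large watermelons of type $W$ approximating these profiles. By rigidity, w.o.p.\ line $i\le m$ of $\chi^\pm$ is within $Ki^{-1/3}B_N$ of its profile.

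We compare in the units of \eqref{eq:airy}. At $s=\pm T$ the change of curvature gains $\vartheta T^2\asymp n_2^{2/3-\alpha/4}$, which exceeds all the errors. On line $m$ the change of curvature loses at most $C\vartheta m^{2/3}\le1/K$, and the rigidity error is $K^{-2}$. Both are smaller than the shift $K^{-1/2}$, and so is the error $C/K$ above. Hence the lines of $\phi$ lie between those of $\chi^-$ and $\chi^+$ on the three sides of the rectangle $|s|\le T$, $i\le m$.

Apply Lemma~\ref{lem:couple} as in the proof of (C2) and (C3), and join the two couplings along $\phi$. With probability tending to one, the rescaled lines of $\phi$ lie between those of $\chi^-$ and $\chi^+$, up to $o(1)$, on compact sets of times. By Lemma~\ref{lem:few} and the edge limit of the Brownian watermelon, the rescaled lines of both $\chi^-$ and $\chi^+$ converge in law to $\mathcal A_i(s)-s^2$. Any joint limit of these two families consists of two ordered families with the same law, and these must coincide. So the rescaled lines of $\phi$ have the same limit.
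\end{proof}

\end{document}
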